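\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,#1)}

\begin{document}

\title[Twists of large order]{Twists of large order and ranks of elliptic curves over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform with trivial nebentypus, and let $\chi$ be a Dirichlet character of large conductor $q$. We show that $L(1/2,f\otimes\chi)\neq0$ whenever the order of $\chi$ is at least $q^{3/4+\varepsilon}$, with no restriction on the prime factors of $q$. For prime $q$ it is enough that the order is at least $q^{7/10+\varepsilon}$. Consequently an elliptic curve over $\Q$ has rank $O(p^{7/10+\varepsilon})$ over the $p$-th cyclotomic field.
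\end{abstract}

\maketitle

\section{Introduction}

The growth of the rank of an elliptic curve $E/\Q$ in abelian extensions is expected to be governed by the central values $L(E,\chi,1)$ of the twists of its $L$-function by Dirichlet characters. One direction of this is a theorem of Kato~\cite[Corollary 14.3]{Kato}: if $L(E,\chi,1)\neq0$, then $\chi$ does not occur in the Galois module $E(\Q^{\mathrm{ab}})\otimes\C$. One would therefore like to have conditions on an individual character $\chi$ which guarantee non-vanishing.

The heuristics of David, Fearnley and Kisilevsky~\cite{DFK} and of Mazur and Rubin~\cite{MR} suggest that $L(E,\chi,1)$ can vanish only if the order of $\chi$ is bounded in terms of $E$. We consider the problem of proving non-vanishing when the order is at least a fixed power of the conductor.

Rohrlich~\cite{Ro1,Ro2} proved that only finitely many twists vanish among the characters that are unramified outside a fixed finite set of primes. For such characters the order and the conductor have the same order of magnitude. Chinta~\cite{Chinta} treated characters of large prime conductor $p$ and order at least $p^{7/8+\varepsilon}$, and deduced that the analytic rank of $E$ over $\Q(\mu_p)$ is $O(p^{7/8+\varepsilon})$. The best exponent that we know of is $45/52=0.865\ldots$, due to Dasgupta and Khan~\cite{DK}.

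We lower the exponent to $7/10$, and we also obtain a bound for all cyclotomic fields. Write $\lambda(q)$ for the exponent of the group $(\Z/q\Z)^\times$.

\begin{cor}\label{cor:rank}
Let $E/\Q$ be a fixed elliptic curve and let $\varepsilon>0$ be fixed. Let $r(q)$ denote either the analytic rank or the Mordell--Weil rank of $E$ over $\Q(\mu_q)$. Then
\[
r(p)\ll p^{7/10+\varepsilon}\quad\text{for all primes }p,
\qquad
r(q)\ll \frac{\varphi(q)}{\lambda(q)}\,q^{3/4+\varepsilon}\quad\text{for all }q\geq1.
\]
In particular $r(q)\ll q^{3/4+\varepsilon}$ for all $q$ outside a set of density zero.
\end{cor}

The corollary comes from the following theorem, in which $L$-functions are normalized to have their central point at $s=1/2$.

\begin{theorem}\label{thm:main}
Let $f$ be a holomorphic newform of even weight $k\geq2$, level $N$ and trivial nebentypus, and let $\eta>0$. There exists $q_0=q_0(f,\eta)$ with the following property. Let $\chi$ be a primitive character of conductor $q\geq q_0$ and order $d$, and assume that one of the following holds:
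\begin{enumerate}
\item[(i)] $d\geq q^{3/4+\eta}$;
\item[(ii)] $q$ is prime and $d\geq q^{7/10+\eta}$.
\end{enumerate}
Then $L(1/2,f\otimes\chi)\neq0$.
\end{theorem}

\begin{remark}
In (i) the conductor need not be coprime to $N$. Thus (i) contains Rohrlich's theorem for $f$, in a form that is uniform in the set of ramified primes. For instance, a character of conductor $p^n$ has order $\gg p^{n-1}$. Hence, over all primes $p$ and all $n\geq5$ together, only finitely many twists of conductor $p^n$ vanish.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} falls well short of the conjectured statement, in which the order only has to exceed a constant. It also does not reach the characters of order $p$ and conductor $p^2$. These would have to be handled in order to prove that $E$ has finite rank over the cyclotomic $\widehat{\Z}$-extension of $\Q$.
\end{remark}

As in the earlier works, we average over Galois conjugates. Let $m\geq1$ be a fixed integer, which will later be chosen in terms of $f$. For a primitive character $\chi$ of conductor $q$ and order $d$, put
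\[
h:=\frac qd,\qquad \mathcal G:=\{\chi^a\colon (a,d)=1,\ a\equiv1\mods m\}.
\]
We write $\av{F(\psi)}$ for the average of $F(\psi)$ over $\psi\in\mathcal G$. Every $\psi\in\mathcal G$ is primitive of conductor $q$ and has the same parity as $\chi$. Throughout, $\varepsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\varepsilon$, $\eta$, $m$ and $f$ (or $E$).

The proof rests on two estimates for such averages. The first says that $\av{\psi(n)}$ is rarely large, even in very short initial intervals.

\begin{prop}\label{prop:short}
Assume that $h\leq q^{3/10}$. Then, for $1\leq U\leq q^2$,
\[
\sum_{n\leq U}\left|\av{\psi(n)}\right|\ll q^{\varepsilon}\left(U^{9/20}+\frac{U^{1/2}}{q^{1/40}}+\frac{hU}{q}\right).
\]
\end{prop}

The second says that the root numbers of the twists do not correlate with the values $\psi(n)$. It is stated in terms of the normalized Gauss sum
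\[
\epsilon(\psi):=\frac1{q^{1/2}}\sum_{u\mods q}\psi(u)e\left(\frac uq\right).
\]

\begin{prop}\label{prop:root}
Assume that $q$ is prime and $h\leq q^{3/10}$. Then, for $(y,q)=1$ and $1\leq U\leq q^{7/10}$,
\[
\sum_{n\leq U}\left|\av{\epsilon(\psi)^2\overline\psi(yn)}\right|\ll q^{\varepsilon}U^{3/4}\left(\frac hq+\frac{h^3}{q^{3/2}}\right)^{1/4}.
\]
\end{prop}

These are proved in Sections~\ref{sec:short} and~\ref{sec:root}. In both we count the elements of small height in a subgroup of $(\Z/q\Z)^\times$ by multiplying several of them together. This device is taken from Bourgain, Konyagin and Shparlinski~\cite{BKS}. Munsch and Shparlinski~\cite{MS} have used it to study Dirichlet $L$-functions averaged over subgroups of characters.

\section{The work of Rohrlich and Chinta}\label{sec:setup}

In this section we set up the mollified Galois average of~\cite{Ro1,Chinta} for an arbitrary conductor, and we explain where our argument differs. From now on we denote the character in Theorem~\ref{thm:main} by $\chi^*$.

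We first separate the primes dividing the level. Let $\pi=\otimes_v\pi_v$ be the automorphic representation generated by $f$. If $p\nmid N$ and $\omega$ is a ramified character of $\Q_p^\times$, then the local factors satisfy
\begin{equation}\label{eq:stable}
L(s,\pi_p\otimes\omega)=1,\qquad \epsilon(s,\pi_p\otimes\omega)=\epsilon(s,\omega)^2.
\end{equation}
By the stability of local factors~\cite[Proposition 3.8]{JL}, there exists $B=B(f)$ such that~\eqref{eq:stable} also holds for $p\mid N$, provided that the conductor exponent of $\omega$ exceeds $B$.

Write $\chi^*=\chi_0\chi$, where $\chi_0$ is the product of those $p$-components of $\chi^*$ for which $p\mid N$ and the conductor exponent is at most $B$. There are $O(1)$ possibilities for $\chi_0$. Hence the conductor $q$ and the order $d$ of $\chi$ are within bounded factors of those of $\chi^*$. In case (ii) we have $\chi=\chi^*$ once $q_0>N$. The notation $h$, $\mathcal G$ and $\av{\cdot}$ will refer to $\chi$.

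Let $g$ be the newform attached to $\pi\otimes\chi_0$, and write
\[
L(s,g)=\sum_{n\geq1}\frac{a(n)}{n^s},\qquad \frac1{L(s,g)}=\sum_{n\geq1}\frac{b(n)}{n^s}.
\]
By Deligne's bound, $|a(n)|$ and $|b(n)|$ are at most the divisor function $\tau(n)$. Let $N'\ll1$ be the largest divisor of the level of $g$ that is coprime to $q$.

Let $\psi\in\mathcal G$. We apply~\eqref{eq:stable} at the primes dividing $q$, and the formula for unramified twists at the other primes. This shows that
\[
L_\psi(s):=L(s,f\otimes\chi_0\psi)=\sum_{n\geq1}\frac{a(n)\psi(n)}{n^s}
\]
has conductor $N'q^2$ and root number $w\,\psi(N')\epsilon(\psi)^2$, where $|w|=1$ and $w$ is the same for all $\psi\in\mathcal G$. For any $Y,Z>0$ with $YZ=N'q^2$, the approximate functional equation~\cite[Theorem 5.3]{IK} now gives
\begin{equation}\label{eq:afe}
L_\psi(1/2)=\sum_{n\geq1}\frac{a(n)\psi(n)}{\sqrt n}V\left(\frac nY\right)+w\,\psi(N')\epsilon(\psi)^2\sum_{n\geq1}\frac{\overline{a(n)}\,\overline\psi(n)}{\sqrt n}V\left(\frac nZ\right).
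\end{equation}
Here
\[
V(x):=\frac1{\Gamma(k/2)}\int_{2\pi x}^\infty e^{-u}u^{k/2-1}\,du
\]
satisfies $0\leq V(x)\leq1$, $V(x)=1+O(x)$ and $V(x)\ll e^{-x}$.

Next we choose $m$. Let $K$ be the number field generated by the Fourier coefficients of $f$ and the values of all the possible characters $\chi_0$. Take $m$ such that $K\cap\Q^{\mathrm{ab}}\subseteq\Q(\mu_m)$. Then every $\psi\in\mathcal G$ equals $\chi^\sigma$ for some automorphism $\sigma$ of $\C$ that fixes $K$.

Shimura's theorem~\cite[Theorem 1]{Sh} implies that the vanishing of $L(1/2,f\otimes\chi^*)$ is preserved when an automorphism of $\C$ is applied to both $f$ and $\chi^*$. (The Dirichlet series used there may differ from ours by finitely many Euler factors, but these are finite and non-zero at the central point.) Consequently
\begin{equation}\label{eq:galois}
L(1/2,f\otimes\chi^*)=0\quad\Longrightarrow\quad L_\psi(1/2)=0\ \text{ for all }\psi\in\mathcal G.
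\end{equation}

For $X\geq1$, define the mollifier
\[
M(\psi):=\sum_{\ell\leq X}\frac{b(\ell)\psi(\ell)}{\sqrt\ell}.
\]
By~\eqref{eq:afe} we have
\begin{equation}\label{eq:moment}
\av{L_\psi(1/2)M(\psi)}=S_1+wS_2,
\end{equation}
where
\begin{equation}\label{eq:S1}
S_1:=\sum_{n\geq1}\frac{c(n)}{\sqrt n}\av{\psi(n)},\qquad c(n):=\sum_{\substack{\ell\mid n\\ \ell\leq X}}b(\ell)\,a\left(\frac n\ell\right)V\left(\frac n{\ell Y}\right),
\end{equation}
and
\begin{equation}\label{eq:S2}
S_2:=\sum_{\substack{\ell\leq X,\ n\geq1\\ (\ell n,q)=1}}\frac{b(\ell)\overline{a(n)}}{\sqrt{\ell n}}V\left(\frac nZ\right)\av{\epsilon(\psi)^2\,\overline\psi\big((N'\ell)^{-1}n\big)}.
\end{equation}
Here and below, inverses of integers are taken modulo $q$. In view of~\eqref{eq:galois}, it is enough to show that~\eqref{eq:moment} is non-zero.

The averages in~\eqref{eq:S1} and~\eqref{eq:S2} can be expressed through subgroups of $(\Z/q\Z)^\times$. Put $m'=(m,d)$. The exponents defining $\mathcal G$ are the units $a\mods d$ with $a\equiv1\mods{m'}$, so $|\mathcal G|=\varphi(d)/\varphi(m')$. We detect the condition $(a,d)=1$ with the M\"obius function. For $t\mid d$, the conditions $t\mid a$ and $a\equiv1\mods{m'}$ are incompatible unless $(t,m')=1$. In that case $tm'\mid d$, and they define a single class $a_t\mods{tm'}$. Summing $\chi^a(n)$ over this class, we obtain
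\begin{equation}\label{eq:decomp}
\av{\psi(n)}=\sum_{\substack{t\mid d\\ (t,m')=1}}\beta_t\,\chi^{a_t}(n)\,\mathbf 1_{n\in H_t},
\end{equation}
where $H_t$ is the kernel of $\chi^{tm'}$ in $(\Z/q\Z)^\times$, and
\begin{equation}\label{eq:sizes}
\beta_t:=\frac{\mu(t)\,d\,\varphi(m')}{tm'\varphi(d)}\ll\frac{q^\varepsilon}t,\qquad |H_t|=\frac{tm'\varphi(q)}d\ll th.
\end{equation}
The sum in~\eqref{eq:decomp} has $O(q^\varepsilon)$ terms. In particular
\begin{equation}\label{eq:complete}
\sum_{n\mods q}\left|\av{\psi(n)}\right|\ll hq^\varepsilon.
\end{equation}

For $(x,q)=1$, let
\[
\Kl(x):=\frac1{q^{1/2}}\sum_{\substack{u,v\mods q\\ uv\equiv x\mods q}}e\left(\frac{u+v}q\right).
\]
This is real, and $|\Kl(x)|\leq\tau(q)$ by Weil's bound~\cite[Corollary 11.12]{IK}. Opening the square of the Gauss sum gives, for $(y,q)=1$,
\begin{equation}\label{eq:kloost}
\av{\epsilon(\psi)^2\overline\psi(y)}=\frac1{q^{1/2}}\sum_{\substack{x\mods q\\ (x,q)=1}}\av{\psi(x)}\Kl(xy).
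\end{equation}
Together with~\eqref{eq:complete}, this yields
\begin{equation}\label{eq:S2trivial}
S_2\ll q^\varepsilon h\left(\frac{XZ}q\right)^{1/2}\qquad\text{for }1\leq X,Z\leq q^2.
\end{equation}

If one uses only~\eqref{eq:complete} in $S_1$ as well, then the terms with $n$ just above $X$ contribute up to $h/X^{1/2}$. One is then forced to take $X$ as large as $h^2$. The remaining terms require $Y<q^2/h^4$ and $Z<q/h^4$, and hence $h<q^{1/8}$. This is the range of Chinta's theorem.

The long mollifier guards against the possibility that a large part of some $H_t$ consists of small integers. That cannot happen, because the products of these integers would also lie in $H_t$. Proposition~\ref{prop:short} makes this precise and lets us take $X$ to be a tiny power of $q$, which gives case (i). For case (ii) we also replace~\eqref{eq:S2trivial} by a bound that exploits cancellation in the sum over $x$ in~\eqref{eq:kloost}.

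\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:rank} assuming Propositions~\ref{prop:short} and~\ref{prop:root}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eta\leq1/100$. Let $\theta=1/4$ in case (i) and $\theta=3/10$ in case (ii). Then $h\ll q^{\theta-\eta}$, so $h\leq q^{3/10}$ when $q$ is large. We take
\[
X=q^{\eta},\qquad Y=N'q^{2-2\theta},\qquad Z=q^{2\theta}.
\]

Consider first $S_1$. We always have $c(n)\ll n^\varepsilon$. For $n\leq X$ the condition $\ell\leq X$ in~\eqref{eq:S1} is vacuous. Since $b$ is the Dirichlet inverse of $a$ and $V(x)=1+O(x)$, it follows that
\[
c(n)=\mathbf 1_{n=1}+O\left(\frac{n^\varepsilon X}Y\right)\qquad(n\leq X).
\]
Hence the terms with $n\leq X$ contribute $1+O(q^{-1})$. By the decay of $V$, the terms with $n>XYq^\varepsilon$ contribute $O(q^{-1})$.

We split the remaining range dyadically and apply Proposition~\ref{prop:short}, noting that $XYq^\varepsilon\leq q^2$. This gives
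\begin{equation}\label{eq:S1final}
\begin{aligned}
S_1-1&\ll q^\varepsilon\max_{X\leq U\leq XYq^\varepsilon}\left(U^{-1/20}+q^{-1/40}+\frac{hU^{1/2}}q\right)\\
&\ll q^\varepsilon\left(q^{-\eta/20}+q^{-1/40}+q^{-\eta/2}\right).
\end{aligned}
\end{equation}

We turn to $S_2$. In case (i), the bound~\eqref{eq:S2trivial} gives
\[
S_2\ll q^{\varepsilon}\cdot q^{1/4-\eta}\cdot q^{\eta/2+1/4-1/2}=q^{-\eta/2+\varepsilon}.
\]
In case (ii), the terms of~\eqref{eq:S2} with $n>Zq^\varepsilon$ contribute $O(q^{-1})$, and $Zq^\varepsilon\leq q^{7/10}$. For each $\ell$ we split the sum over $n$ dyadically and apply Proposition~\ref{prop:root} with $y=(N'\ell)^{-1}$. Summing trivially over $\ell$, we obtain
\[
S_2\ll q^\varepsilon X^{1/2}Z^{1/4}\left(\frac hq+\frac{h^3}{q^{3/2}}\right)^{1/4}
\ll q^{\eta/2+\varepsilon}\left(q^{-1/40}+q^{-3\eta/4}\right)\ll q^{-\eta/4+\varepsilon}.
\]

Taking $\varepsilon$ small in terms of $\eta$, we conclude from~\eqref{eq:moment} and~\eqref{eq:S1final} that in both cases
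\[
\av{L_\psi(1/2)M(\psi)}=1+O\left(q^{-\eta/21}\right).
\]
For large $q$ this is non-zero, and the theorem follows from~\eqref{eq:galois}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
We may assume that $q\geq3$. Let $f$ be the newform of weight $2$ attached to $E$ by the modularity theorem~\cite{BCDT}, and let $N$ be its level. Let $\mathcal Z$ be the set of characters modulo $q$ whose primitive twist vanishes at the central point.

By Theorem~\ref{thm:main}, every element of $\mathcal Z$ has order at most $D$, where $D\ll q^{3/4+\varepsilon}$ in general and $D\ll q^{7/10+\varepsilon}$ for prime $q$. The character group modulo $q$ is the product of a cyclic group of order $\lambda(q)$ and a group of order $\varphi(q)/\lambda(q)$. Hence
\begin{equation}\label{eq:Zcount}
|\mathcal Z|\leq\sum_{\substack{d\mid\lambda(q)\\ d\leq D}}d\,\frac{\varphi(q)}{\lambda(q)}\ll q^\varepsilon D\,\frac{\varphi(q)}{\lambda(q)}.
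\end{equation}
It remains to show that each element of $\mathcal Z$ contributes $O(q^\varepsilon)$ to $r(q)$.

The $L$-function of $E$ over $\Q(\mu_q)$ is the product of the primitive twists, and each of these vanishes to order $O(\log q)$ by~\cite[Proposition 5.7]{IK}. This settles the case of the analytic rank.

For the Mordell--Weil rank, Kato's theorem shows that only characters in $\mathcal Z$ occur in $E(\Q(\mu_q))\otimes\C$. Let $\chi$ be such a character, of order $d$. It cuts out a cyclic field $K_\chi$ of degree $d$, whose discriminant is at most $q^d$ in absolute value. The field $F=K_\chi(E[2])$ then has degree at most $6d$, and its discriminant satisfies $\log|\Delta_F|\ll d\log q$.

By Minkowski's theorem, the class number $h_F$ is at most the number of ideals of norm at most $|\Delta_F|^{1/2}$. Thus $h_F\leq|\Delta_F|\zeta_F(2)\leq|\Delta_F|\zeta(2)^{6d}$. Let $S$ be the set of places of $F$ that are archimedean or divide $2N$, so that $|S|\ll d$. Complete $2$-descent~\cite[Proposition X.1.4]{Sil} gives
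\[
\operatorname{rank}E(K_\chi)\leq\operatorname{rank}E(F)\leq2\left(|S|+\log_2h_F\right)\ll d\log q.
\]
The $\varphi(d)$ conjugates of $\chi$ occur with equal multiplicity in $E(K_\chi)\otimes\C$. So the multiplicity of $\chi$ is $\ll(d/\varphi(d))\log q\ll q^\varepsilon$, as required.

The two bounds of the corollary now follow from~\eqref{eq:Zcount}. The last assertion holds because $\lambda(q)=q^{1-o(1)}$ outside a set of density zero, by a theorem of Erd\H{o}s, Pomerance and Schmutz~\cite{EPS}.
\end{proof}

\section{Proof of Proposition~\ref{prop:short}}\label{sec:short}

For a subgroup $H$ of $(\Z/q\Z)^\times$ and $U\geq1$, we define
\begin{align*}
I_H(U)&:=\left|\{1\leq n\leq U\colon n\in H\}\right|,\\
R_H(U)&:=\left|\{1\leq u,v\leq U^{1/2}\colon (u,v)=(uv,q)=1,\ uv^{-1}\in H\}\right|.
\end{align*}
The second quantity is needed only in Section~\ref{sec:root}, but the two can be estimated together.

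We use the following result of Bourgain, Konyagin and Shparlinski~\cite{BKS} (see also~\cite{Cil}). If $\mathcal A$ and $\mathcal B$ are sets of positive rational numbers with numerators and denominators at most $W$, then their product set satisfies
\begin{equation}\label{eq:BKS}
|\mathcal A\mathcal B|\gg_\varepsilon W^{-\varepsilon}|\mathcal A||\mathcal B|.
\end{equation}

\begin{lemma}\label{lem:small}
Let $t\geq1$ and $1\leq h\leq q^{3/10}$, and let $H$ be a subgroup of $(\Z/q\Z)^\times$ with $|H|\ll th$. Then, for $1\leq U\leq q^2$,
\[
I_H(U)+R_H(U)\ll tq^\varepsilon\left(U^{9/20}+\frac{U^{1/2}}{q^{1/40}}+\frac{hU}q\right).
\]
\end{lemma}

\begin{proof}
We first show that, for every fixed integer $r\geq1$,
\begin{equation}\label{eq:rfold}
I_H(U)+R_H(U)\ll_r U^\varepsilon|H|^{1/r}\left(1+\frac{U^r}q\right)^{1/r}.
\end{equation}

A product of $r$ integers counted by $I_H(U)$ is an integer up to $U^r$ whose residue lies in $H$. There are at most $|H|(1+U^r/q)$ such integers, and by the divisor bound each of them arises in $O_r(U^\varepsilon)$ ways. This proves~\eqref{eq:rfold} for $I_H(U)$.

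Now let $\mathcal A$ be the set of fractions $u/v$ counted by $R_H(U)$. By repeated use of~\eqref{eq:BKS}, the products of $r$ elements of $\mathcal A$ take $\gg_r U^{-\varepsilon}|\mathcal A|^r$ distinct values. In lowest terms, each such product has numerator and denominator at most $U^{r/2}$ and coprime to $q$, and its residue lies in $H$.

Suppose that two distinct reduced fractions $u/v$ and $u'/v'$ of this kind have the same residue. Then $uv'-u'v$ is a non-zero multiple of $q$. The vectors $(u,v)$ and $(u',v')$ have length at most $(2U^r)^{1/2}$, so the angle between them is at least $q/(2U^r)$. Each residue class therefore contains $O(1+U^r/q)$ of the products. This proves~\eqref{eq:rfold} for $R_H(U)$.

We now choose $r$ according to the size of $U$, using in each case that $|H|^{1/r}\ll th^{1/r}$.

If $U\leq q^\varepsilon$, the trivial bound $I_H(U)+R_H(U)\leq2U$ suffices.

If $q^\varepsilon<U\leq q^{1/2}$, let $r$ be the integer with $U^r\leq q<U^{r+1}$. Then $2\leq r\leq1/\varepsilon$, and the claim follows from~\eqref{eq:rfold} because
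\[
h^{1/r}\leq U^{\frac3{10}\cdot\frac{r+1}r}\leq U^{9/20}.
\]

If $q^{1/2}<U\leq q^{13/20}$, we take $r=2$ and note that
\[
\left(\frac{hU^2}q\right)^{1/2}\leq\frac U{q^{7/20}}\leq\frac{U^{1/2}}{q^{1/40}}.
\]

Finally, if $U>q^{13/20}$, we take $r=1$. The bound in~\eqref{eq:rfold} is then $\ll tq^\varepsilon(h+hU/q)$, and $h\leq q^{3/10}\leq U^{1/2}q^{-1/40}$.
\end{proof}

By~\eqref{eq:decomp} and~\eqref{eq:sizes} we have
\[
\sum_{n\leq U}\left|\av{\psi(n)}\right|\ll q^\varepsilon\sum_{\substack{t\mid d\\ (t,m')=1}}\frac{I_{H_t}(U)}t.
\]
Applying Lemma~\ref{lem:small} to each of the $O(q^\varepsilon)$ terms gives Proposition~\ref{prop:short}.

\section{Proof of Proposition~\ref{prop:root}}\label{sec:root}

Let $q$ be prime. We need the following consequence of the work of Deligne and Katz (see~\cite[Proposition 3.2]{FGKM}). If $x_1,\dots,x_4\in(\Z/q\Z)^\times$ and some value occurs an odd number of times among them, then
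\begin{equation}\label{eq:products}
\sum_{z\in(\Z/q\Z)^\times}\Kl(x_1z)\Kl(x_2z)\Kl(x_3z)\Kl(x_4z)\ll q^{1/2},
\end{equation}
with an absolute implied constant.

\begin{lemma}\label{lem:kloost}
Let $q$ be prime, let $t\geq1$ and $1\leq h\leq q^{3/10}$, and let $H$ be a subgroup of $G=(\Z/q\Z)^\times$ with $|H|\ll th$. Let $\xi$ be a character of $H$, and put
\[
\mathcal K(z):=\sum_{x\in H}\xi(x)\Kl(xz).
\]
Then, for $y\in G$ and $1\leq U\leq q^{7/10}$,
\[
\sum_{n\leq U}|\mathcal K(yn)|\ll tq^\varepsilon U^{3/4}\left(qh+q^{1/2}h^3\right)^{1/4}.
\]
\end{lemma}

\begin{proof}
For $x\in H$ we have $\mathcal K(xz)=\overline\xi(x)\mathcal K(z)$, so $|\mathcal K|$ is a function on $G/H$. For a coset $z\in G/H$, let $\nu(z)$ be the number of $n\leq U$ for which $yn$ lies in this coset. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\begin{aligned}
\sum_{n\leq U}|\mathcal K(yn)|&=\sum_{z\in G/H}\nu(z)|\mathcal K(z)|\\
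&\leq U^{1/2}\Bigg(\sum_{z\in G/H}\nu(z)^2\Bigg)^{1/4}\Bigg(\sum_{z\in G/H}|\mathcal K(z)|^4\Bigg)^{1/4}.
\end{aligned}
\end{equation}

The sum of $\nu(z)^2$ counts the pairs $n_1,n_2\leq U$ with $n_1n_2^{-1}\in H$. A reduced fraction $u/v$ equals $n_1/n_2$ for at most $U/\max(u,v)$ such pairs. We split dyadically according to the size $W$ of $\max(u,v)$ and apply Lemma~\ref{lem:small}. Since $hU\leq q$, this gives
\begin{equation}\label{eq:energy}
\begin{aligned}
\sum_{z\in G/H}\nu(z)^2&\ll Uq^\varepsilon\max_{1\leq W\leq U}\frac{R_H(W^2)}W\\
&\ll tUq^\varepsilon\left(1+\frac{hU}q\right)\ll tUq^\varepsilon.
\end{aligned}
\end{equation}

Next we expand the fourth power and sum over all of $G$. There are at most $3|H|^2$ quadruples in $H^4$ in which every value occurs an even number of times, and each contributes $O(q)$ by Weil's bound. The other quadruples are covered by~\eqref{eq:products}. Hence
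\begin{equation}\label{eq:fourth}
\begin{aligned}
\sum_{z\in G/H}|\mathcal K(z)|^4=\frac1{|H|}\sum_{z\in G}|\mathcal K(z)|^4&\ll q|H|+q^{1/2}|H|^3\\
&\ll t^3\left(qh+q^{1/2}h^3\right).
\end{aligned}
\end{equation}
Inserting~\eqref{eq:energy} and~\eqref{eq:fourth} into~\eqref{eq:holder} proves the lemma.
\end{proof}

Let $\mathcal K_t$ denote the sum $\mathcal K$ formed with $H=H_t$ and with $\xi$ the restriction of $\chi^{a_t}$ to $H_t$. By~\eqref{eq:kloost} and~\eqref{eq:decomp},
\[
\av{\epsilon(\psi)^2\overline\psi(yn)}=\frac1{q^{1/2}}\sum_{\substack{t\mid d\\ (t,m')=1}}\beta_t\,\mathcal K_t(yn).
\]
We take absolute values, sum over $n\leq U$, and apply Lemma~\ref{lem:kloost} to each of the $O(q^\varepsilon)$ values of $t$. Since $\beta_t\ll q^\varepsilon/t$, we obtain
\[
\sum_{n\leq U}\left|\av{\epsilon(\psi)^2\overline\psi(yn)}\right|\ll q^{-1/2+\varepsilon}\,U^{3/4}\left(qh+q^{1/2}h^3\right)^{1/4}.
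\]
This is the bound of Proposition~\ref{prop:root}.

\end{document}
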